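# Motivic relations on the universal Jacobian: the lower floors of the house

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yin conjectured that every relation in the tautological ring of the universal Jacobian comes from the motivic $\mathfrak{sl}_2$-action. We prove this in every genus $g$ and every codimension, for all Beauville levels $j\le(2g-4)/3$. This is about twice the range in which stable cohomology can describe the ring. In these levels the tautological ring injects into cohomology, and its dimensions are given by a two-term formula of Weyl type. For $j\le(2g-7)/3$, all the cohomology in Leray degree $j$ is tautological. The proof assembles the homology of the universal Jacobians of all genera into one differential ring, in which the Fourier transform turns Harer's stabilization into a second stabilization.

## Introduction

There are many ways to produce relations between tautological classes, but few ways to show that a list of relations is complete. For a long time the main one was to check that the list already makes the ring Gorenstein, as predicted by Faber [Fab99]. Pixton [Pix26] has shown that this prediction fails for $\mathscr M_{25}$. Here we prove a completeness theorem for the universal Jacobian without using an intersection pairing.

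**0.1.** *Motivic relations.* — Let $\pi\colon\mathscr J_{g,1}\to\mathscr M_{g,1}$ be the universal Jacobian. Its tautological ring has a bigrading
$$\mathscr T(\mathscr J_{g,1})=\bigoplus_{i,j}\mathscr T_{(i,j)}.$$
A class in $\mathscr T_{(i,j)}$ has codimension $(i+j)/2$, and $[N]^*$ multiplies it by $N^i$. We call $i$ the *weight* and $j$ the *level*. They number the columns and the floors of the Dutch house of [Yin14].

Yin found generators for this ring and described the $\mathfrak{sl}_2$-action on them. Classes of weight greater than $2g$ vanish, and so does everything obtained from them by applying $\mathfrak{sl}_2$. This source of relations goes back to Polishchuk [Pol05]. Write $\tilde{\mathscr T}$ for the ring presented by these generators and *motivic relations*. Conjecture 6.17 of [Yin14] says that the surjection
$$\Theta\colon\tilde{\mathscr T}\longrightarrow\mathscr T(\mathscr J_{g,1})$$
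is an isomorphism. It is verified there by computer for $g\le7$.

**0.2.** *Main results.* — The cycle class map sends $\mathscr T_{(i,j)}$ to
$$H_{(i,j)}:=H^j(\mathscr M_{g,1};R^i\pi_*\mathbb Q).$$
None of the following statements restricts the weight.

**Theorem 1.** — *Suppose that $3j\le2g-4$. Then for every $i$ the map $\Theta\colon\tilde{\mathscr T}_{(i,j)}\to\mathscr T_{(i,j)}$ is bijective, and the cycle class map $\mathscr T_{(i,j)}\to H_{(i,j)}$ is injective.*

**Theorem 2.** — *Suppose that $3j\le2g-7$. Then $\mathscr T_{(i,j)}\to H_{(i,j)}$ is bijective for every $i$.*

To state the dimension formula, define integers $n(i,j)$ by
$$\sum_{i,j}n(i,j)s^it^j=\frac1{1-t^2}\prod_{l\ge1}\ \prod_{\substack{0\le k\le l+2\\ k\equiv l\bmod 2}}\frac1{1-s^kt^l}.$$
They do not depend on $g$.

**Theorem 3.** — *Suppose that $3j\le2g-4$. Then*
$$\dim\mathscr T_{(i,j)}=\sum_{m\ge0}\big(n(i-2m,j)-n(2g+2-i+2m,j)\big).$$
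*In particular, for $0\le i\le g$ the primitive part of $\mathscr T_{(i,j)}$ has dimension*
$$n(i,j)-n(2g+2-i,j).$$

The first term is the stable dimension. The second counts the relations, and is obtained from the first by the shifted Weyl reflection of $\mathfrak{sl}_2$. For $i+j$ even it is nonzero as soon as $3j\ge2g+2-i$. Thus in the middle of the house, relations occur from level about $g/3$ on.

**0.3.** *Method.* — The homology groups of the Jacobian bundles over all the mapping class groups form a ring $R$. It has two distinguished elements $x,y$ in genus one: a point and the fundamental class of an elliptic curve. Multiplication by $x$ is Harer's stabilization, so $R[x^{-1}]$ is known. The Fourier transform exchanges $x$ and $y$, so $R[y^{-1}]$ is known too. The problem is to control what happens where both vanish.

We do this with a derivation of $R$, obtained by dragging a subsurface around a new handle. It shows that the level one classes of genus two are nilpotent modulo $(x,y)$. These classes are the only obstruction to a vanishing line of slope $2/3$.

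**0.4.** The stable cohomology of the universal Jacobian is due to Looijenga [Loo96] and Kawazumi [Kaw08], combined with the theorem of Madsen and Weiss [MW07]. Miller, Patzt, Petersen and Randal-Williams [MPPR24] proved stability in a range independent of the irreducible coefficient system. By Theorem 3, such a range cannot extend beyond level about $g/3$. Tautological groups with arbitrary symplectic coefficients in low genus are studied in [PTY21].

Section 4 applies the theory of $E_2$-cells of Galatius, Kupers and Randal-Williams ([GKR18], [GKR19]). The role of nilpotence in vanishing lines is developed in [RW25]. Exterior algebra coefficients were treated multiplicatively, for hyperelliptic curves, in [BDPW23]. The cycles behind our derivation are of the kind used by Church and Farb [CF12].

We do not prove the whole conjecture. Our range does not reach the levels near $g$, where the Gorenstein property first comes into question. In weight $0$ it is within the classical stable range, so we say nothing new about the Faber–Zagier conjecture for $\mathscr M_g$. Note also that completeness cannot be taken for granted: Pixton's relations are incomplete in the cohomology of $\overline{\mathscr M}_{2,14}$ [CKPPPS26].

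*Conventions.* — We work over $\mathbb C$. Chow groups, homology and cohomology have rational coefficients. An element of weight $i$ and level $j$ is called even or odd according to the parity of $i+j$.

## 1. Tautological classes and motivic relations

We recall what we need from [Yin14], and reduce Theorem 1 to a statement in cohomology.

**1.1.** Let $\iota\colon C\to J$ be the Abel–Jacobi embedding of a family of pointed curves. Let $\theta$ be the theta class, put $\eta=\iota^*\theta$, and let $\ell$ be the Poincaré class on the fibre product $C\times J$. For $i,j\ge0$ with $i\le j+2$ and $i+j$ even, Yin's classes are
$$p_{i,j}=\frac1{i!}\,\mathrm{pr}_{2*}\big(\eta^{(j-i+2)/2}\,\ell^i\big)\in\mathscr T_{(i,j)}.\tag{1.1}$$
We have $p_{0,0}=g$ and $p_{2,0}=-\theta$. We put $p_{i,j}=0$ if an index is negative.

Together with $\psi\in\mathscr T_{(0,2)}$, these classes generate the tautological ring. The $\mathfrak{sl}_2$-action is as follows ([Yin14], Theorem 3.5). The operator $e$ is multiplication by $p_{2,0}$, the operator $h$ is $i-g$ in weight $i$, and
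$$f=\frac12\sum_{i,j,k,l}\Big(\psi\,p_{i-1,j-1}p_{k-1,l-1}-\tbinom{i+k-2}{i-1}p_{i+k-2,j+l}\Big)\frac{\partial^2}{\partial p_{i,j}\partial p_{k,l}}+\sum_{i,j}p_{i-2,j}\frac{\partial}{\partial p_{i,j}}.\tag{1.2}$$

**1.2.** Let $A$ be the bigraded polynomial ring on symbols $\psi$ and $p_{i,j}$, with $(i,j)\ne(0,0)$. For each $g$, the formulas above with $p_{0,0}=g$ define an $\mathfrak{sl}_2$-action on $A$. Let $I_g$ be the smallest subrepresentation containing all elements of weight greater than $2g$. Multiplication by $\psi$ commutes with the action, so $\psi I_g\subset I_g$.

The number $n(i,j)$ counts the monomials of bidegree $(i,j)$ not divisible by $p_{2,0}$. It vanishes for $i>3j$.

Yin also sets $p_{i,j}=0$ for $j>2g-2$, which makes no difference in the levels we consider. His ideal of relations contains $I_g$. We therefore have maps
$$(A/I_g)_{(i,j)}\twoheadrightarrow\tilde{\mathscr T}_{(i,j)}\twoheadrightarrow\mathscr T_{(i,j)}\longrightarrow H_{(i,j)}.\tag{1.3}$$
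To prove Theorem 1 it suffices to show that their composite is injective.

Here $H_{(i,j)}$ is identified with the subspace of $H^{i+j}(\mathscr J_{g,1})$ on which $[N]^*=N^i$. The $\mathfrak{sl}_2$-action on these groups is induced by the fibrewise Lefschetz action on $R^*\pi_*\mathbb Q$.

## 2. The homology ring of the Jacobians of all genera

We pass to homology, where the genus can be raised. The motivic relations then become a finiteness condition in a localization.

**2.1.** Let $\Sigma_g$ be an oriented surface of genus $g$ with one boundary circle. Let $\Gamma_g$ be its mapping class group relative to the boundary, and put $H_g=H_1(\Sigma_g)$. The moduli space of curves with a point and a nonzero tangent vector is a classifying space for $\Gamma_g$. It is a $\mathbb C^*$-bundle over $\mathscr M_{g,1}$ with Euler class $-\psi$. Put
$$R_g(i,j)=H_j(\Gamma_g;\Lambda^iH_g),\qquad R_{g,j}=\bigoplus_iR_g(i,j),\qquad R=\bigoplus_{g\ge0}\bigoplus_jR_{g,j}.$$
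The genus $g$ part $R_g$ is the homology of the Jacobian bundle over $B\Gamma_g$. Boundary connected sum makes $R$ a ring, graded commutative for the degree $i+j$.

**2.2.** Write $e^t,f^t,h^t$ for the transposed operators on $R_g$, so that $f^t$ raises the weight by $2$. The representation $\Lambda^*(H_g\oplus H_{g'})$ of $\mathfrak{sl}_2$ is the tensor product of $\Lambda^*H_g$ and $\Lambda^*H_{g'}$. Hence these operators are derivations of $R$.

They integrate to an action of $\mathrm{SL}_2(\mathbb Q)$ by ring automorphisms. The Weyl element $w$, which is the Fourier transform up to sign, maps $R_g(i,j)$ onto $R_g(2g-i,j)$.

Let $x\in R_1(0,0)$ be the class of a point, and put $y=f^tx\in R_1(2,0)$. Then $w$ exchanges $x$ and $y$ up to sign. The symplectic coinvariants of $\Lambda^iH_g$ are one-dimensional for even $i\le2g$ and zero otherwise. It follows that
$$\bigoplus_gR_{g,0}=\mathbb Q[x,y].\tag{2.1}$$

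**2.3.** Formula (1.1) makes sense for any bundle of surfaces $\Sigma_g$ with trivialized boundary. Indeed, there is a fibrewise Abel–Jacobi map to the associated torus bundle, which sends the boundary to the zero section and induces the identity on $H_1$. Since tori are aspherical, this map is unique up to homotopy.

For a boundary connected sum, we may take the two Abel–Jacobi maps into the two factors of the torus. The fibre integral (1.1) is then the sum of the integrals over the two pieces. In other words, the classes $p_{i,j}$ are *additive*.

**2.4.** *Stable results.* — Put $\bar A=A/\psi A$. We use two known theorems.

(i) For fixed $(i,j)$ and large $g$, the map $\bar A_{(i,j)}\to H^j(\Gamma_g;\Lambda^iH_g^\vee)$ is an isomorphism ([Loo96], [Kaw08], [MW07]). By [Yin14], Lemma 3.6, the variables $p_{i,j}$ map to nonzero multiples of the generalized Morita–Mumford classes in which this theorem is usually stated.

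(ii) The stabilization $H_j(\Gamma_g)\to H_j(\Gamma_{g+1})$ is surjective for $3j\le2g$ ([Har85], with this range in [HVW22]).

**2.5.** Let $P$ be the bigraded dual of $\bar A$. Give it the product dual to the coproduct for which the $p_{i,j}$ are primitive. It is a polynomial ring on the functionals $s_{i,j}$ that take the value $1$ on $p_{i,j}$ and $0$ on all other monomials. By additivity, we have a ring homomorphism
$$\mathrm{ev}\colon R\longrightarrow K:=P[x^{\pm1}],\qquad a\longmapsto x^g\langle a,-\rangle\quad(a\in R_g).$$
It sends $y$ to $xs_{2,0}$. By 2.4 (i), it identifies $R[x^{-1}]$ with $K$.

The $\mathfrak{sl}_2$-action extends to $K$ by the quotient rule. Let $B\subset K$ be the subring of elements that generate a finite-dimensional representation. It contains $\mathrm{ev}(R)$. Let $N$ be the kernel of $\mathrm{ev}$.

**2.6. Lemma.** — (i) *The ideal $N$ is both the $x$-power torsion and the $y$-power torsion of $R$.*

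(ii) *Every element of $B/\mathrm{ev}(R)$ is killed by a power of $x$ and by a power of $y$.*

(iii) *If $b\in P$ vanishes on the image of $I_g$ in $\bar A$, then $x^gb\in B$.*

*Proof.* The assertions about $x$ hold because $K=R[x^{-1}]$. The map $\mathrm{ev}\colon R\to B$ is a homomorphism of rings with $\mathrm{SL}_2(\mathbb Q)$-action. Applying $w$ to its kernel and cokernel gives the assertions about $y$.

For (iii), we claim that the action on $K_g=x^gP$ is the transpose of the genus $g$ action on $\bar A$. Fix $b\in P$. For large $g$ the element $x^gb$ comes from $R_g$, and the claim holds for it by the definition of the action on $R_g$. Both actions depend affine-linearly on $g$, by the Leibniz rule on one side and by (1.2) with $\psi=0$ on the other. So they agree for all $g$.

The annihilator of $I_g$ is thus a subrepresentation of $K_g$. Its weights lie between $0$ and $2g$, so it is finite-dimensional in each level. ∎

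## 3. Dragging a subsurface around a handle

We construct a derivation of $R$. It gives a nilpotence statement, and a supply of classes of small genus.

**3.1.** Choose simple closed curves $\alpha,\beta$ in $\Sigma_1$ meeting once, and an annulus around $\alpha$ with boundary curves $\alpha^+,\alpha^-$. Remove from this annulus a disc disjoint from $\beta$, and glue in $\Sigma_g$. The result is a copy of $\Sigma_{g+1}$.

The bounding pair map $\rho=T_{\alpha^+}T_{\alpha^-}^{-1}$ drags $\Sigma_g$ once along $\alpha$. It acts trivially on $H_{g+1}$ and commutes with $\Gamma_g$. The homomorphism $\langle\rho\rangle\times\Gamma_g\to\Gamma_{g+1}$ and the exterior product therefore give a map
$$H_1(\langle\rho\rangle;\mathbb Q\beta)\otimes H_j(\Gamma_g;\Lambda^iH_g)\longrightarrow H_{j+1}(\Gamma_{g+1};\Lambda^{i+1}H_{g+1}).$$
Inserting the even class $[\rho]\otimes\beta$, we obtain
$$D\colon R_g(i,j)\longrightarrow R_{g+1}(i+1,j+1).$$
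Inner automorphisms act trivially on homology, so $D$ does not depend on the identification with $\Sigma_{g+1}$.

**3.2. Proposition.** — (i) *We have $D(ab)=D(a)\,b+a\,D(b)$.*

(ii) *For a suitable orientation of $\beta$, and all $a\in R_g$ and $Q\in\bar A$, we have*
$$\langle Da,Q\rangle=\Big\langle a,\ \sum_{i,j}p_{i-1,j-1}\frac{\partial Q}{\partial p_{i,j}}\Big\rangle,\qquad\text{where }p_{0,0}=g.$$

*Proof.* (i) Let $a$ and $b$ be carried by two disjoint subsurfaces of $\Sigma_g$. Divide the annulus by a third curve $\alpha^0$, so that each half contains one of them. Then $\rho=\rho_1\rho_2$, with
$$\rho_1=T_{\alpha^+}T_{\alpha^0}^{-1},\qquad\rho_2=T_{\alpha^0}T_{\alpha^-}^{-1}.$$
These two maps act trivially on homology. They commute with each other and with the mapping class groups of both subsurfaces. Since $[\rho]=[\rho_1]+[\rho_2]$ in $H_1(\mathbb Z^2)$, the class $D(ab)$ is a sum of two terms.

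A neighbourhood of the union of $\beta$ and the first half is the surface used to define $Da$. It is disjoint from the second subsurface, and the complement of the two is a pair of pants. So the first term is $D(a)\,b$. In the same way the second is $a\,D(b)$.

(ii) Consider the family of surfaces over $S^1\times B\Gamma_g$ defined in 3.1. Its torus bundle is $E\times J$, where $E$ is the constant Jacobian of $\Sigma_1$ and $J$ is the Jacobian bundle of $\Sigma_g$. We restrict to the circle $\beta\subset E$.

Pinch the boundary of $\Sigma_g$ to a point. The Abel–Jacobi map may then be chosen as the identity on the constant torus $E$, and as $\gamma(t)+\iota$ on $\Sigma_g$. Here $\gamma\colon S^1\to E$ runs once along $\alpha$.

The constant torus contributes to (1.1) only for $(i,j)=(0,0)$ and $(2,0)$, and the latter contribution vanishes on $\beta$. On $\Sigma_g$ the class $\eta$ is unchanged, because $H^2(S^1)=0$. The class $\ell$ becomes $\ell+\xi$, where $\xi$ generates $H^2(S^1\times\beta;\mathbb Z)$. As $\xi^2=0$, each variable $p_{i,j}$ restricts to
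$$p_{i,j}+\xi\,p_{i-1,j-1}.$$
Integration over $S^1\times\beta$ extracts the coefficient of $\xi$. ∎

**3.3.** Put $u=Dx\in R_2(1,1)$ and $v=f^tu\in R_2(3,1)$. By Proposition 3.2 and (1.2), we have
$$\mathrm{ev}(u)=x^2s_{1,1},\qquad\mathrm{ev}(v)=x^2s_{3,1}.$$
The classes $u,v$ span a copy of the standard representation of $\mathfrak{sl}_2$. By 2.4, we can choose $c\in R_3(0,2)$ with $\langle c,p_{0,2}\rangle=1$.

The space $\bar A_{(2,2)}$ has a basis of three monomials. Additivity, (1.2) and Proposition 3.2 give the following values for four elements of $R_4(2,2)$.

| | $p_{2,0}p_{0,2}$ | $p_{1,1}^2$ | $p_{2,2}$ |
|---|---|---|---|
| $u^2$ | $0$ | $2$ | $0$ |
| $x\,Du$ | $0$ | $4$ | $1$ |
| $x\,f^tc$ | $3$ | $-1$ | $1$ |
| $y\,c$ | $1$ | $0$ | $0$ |

Consequently
$$z:=5u^2-2x\,Du+2x\,f^tc-6yc\in N.\tag{3.1}$$
The subspace $xR_3+yR_3+N$ is stable under $\mathfrak{sl}_2$. Applying $f^t$ twice, we find
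$$u^2,\ uv,\ v^2\in xR_3+yR_3+N.\tag{3.2}$$

So far we only know that $z$ vanishes after stabilization. The derivation turns this into information about $R$ itself.

**3.4. Proposition.** — *The classes $u$ and $v$ are nilpotent in $R/(x,y)$.*

*Proof.* The even part of $R$ is a commutative $\mathbb Q$-algebra preserved by $D$. A derivation of such an algebra preserves its nilradical. So $D$ acts on the reduced quotient, in which we now compute.

By Lemma 2.6 (i), the element $z$ is killed by powers of $x$ and of $y$. Hence $xz=yz=0$. Applying $D$ to $xz=0$ gives $uz+x\,Dz=0$. Multiplying by $z$ gives $uz^2=0$, and so $uz=0$.

Now (3.1) shows that $z$ lies in the ideal $(u,x,y)$. Therefore $z^2=0$, and $z=0$ in the reduced quotient. Thus $z$ is nilpotent in $R$, and by (3.1) a power of $u$ lies in $(x,y)$. Applying $w$ gives the statement for $v$. ∎

**3.5. Proposition.** — *If $3j\le2g-1$, the map $R_{g,j}\to\big(R[y^{-1}]/(x)\big)_{g,j}$ is surjective.*

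*Proof.* After applying $w$, we must prove that $R_{g,j}$ surjects onto $(K/yK)_{g,j}$, where
$$K/yK=\mathbb Q[x^{\pm1}][s_{k,l}:l\ge1].$$

For each variable $p_{k,l}$ with $l\ge2$, we find a class $t_{k,l}$ of bidegree $(k,l)$ and genus at most $3l/2$, such that $\langle t_{k,l},p_{k,l}\rangle=1$. If $k=0$, such a class exists by 2.4. In the other cases take
$$t_{l+2,l}=D^ly,\qquad t_{l,l}=D^lx,\qquad t_{k,l}=D^kt_{0,l-k}\quad(0<k\le l-2).$$
The first two have genus $l+1\le3l/2$. The third has genus at most $k+3(l-k)/2\le 3l/2$. The pairings equal $1$ by Proposition 3.2 (ii).

Up to a power of $x$, the element $\mathrm{ev}(t_{k,l})$ is $s_{k,l}$ plus decomposable terms. So $u$, $v$ and the $t_{k,l}$ generate $K/yK$ over $\mathbb Q[x^{\pm1}]$.

Take a monomial of level $j$ in these generators, and group its factors $u,v$ in pairs. By (3.2), each pair equals $x$ times the image of a class of genus $3$. At most one factor, of genus $2$ and level $1$, is left over. Up to a power of $x$, the monomial therefore comes from a class of genus at most $(3j+1)/2\le g$. Multiplying that class by a nonnegative power of $x$ brings it to genus $g$. ∎

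## 4. A vanishing line

We replace $R$ by a free commutative differential graded algebra whose generators have large level. We then bound the homology of its quotient by $x$ and $y$.

**4.1. Lemma.** — *The classes $u,v$ form a basis of $R_{2,1}$.*

*Proof.* Let $\Gamma$ be the mapping class group of the closed surface of genus $2$, and write $H=H_2$. The kernel of $\Gamma_2\to\Gamma$ is the fundamental group of the unit tangent bundle (see [FM12]). It acts trivially on $H$, and its rational abelianization is $H$. We obtain an exact sequence
$$(H\otimes\Lambda^iH)_\Gamma\longrightarrow R_2(i,1)\longrightarrow H_1(\Gamma;\Lambda^iH)\longrightarrow0.$$
The first term has dimension $1$ for $i=1,3$, and vanishes otherwise. Since $u$ and $v$ are nonzero, it remains to show that the last term vanishes.

For odd $i$ this holds because the hyperelliptic involution is central and acts by $-1$. For trivial coefficients it holds because $H_1(\Gamma;\mathbb Z)=\mathbb Z/10$.

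The remaining coefficient system is the primitive part $V\subset\Lambda^2H$. We have $H_1(\mathrm{Sp}_4(\mathbb Z);V)=0$ by [BMS67], Section 16. The Torelli group in genus $2$ is generated by the conjugates of one separating twist [Pow78]. Hence $H_1(\Gamma;V)$ is a quotient of the coinvariants of $V$ under the stabilizer of a separating curve.

This stabilizer acts through $\mathrm{SL}_2(\mathbb Z)^2\rtimes\mathbb Z/2$. The coinvariants of $\mathrm{SL}_2(\mathbb Z)^2$ are spanned by the difference of the symplectic forms of the two halves, and exchanging the halves changes its sign. So the coinvariants vanish. ∎

In the rest of this section, differentials preserve genus and weight and lower the level by $1$. The sign rule refers to the total degree $i+j$.

**4.2. Proposition.** — *There is a differential graded algebra $\mathbf M=(\operatorname{Sym}Y,d)$, free as a graded commutative algebra, such that $H(\mathbf M)\cong R$ as trigraded rings, and with the following generators:*

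(a) *cycles representing $x$ and $y$;*

(b) *at most two further even cycles of genus $2$ and level $1$, each representing $u$ or $v$;*

(c) *elements whose genus $g$ and level $j$ satisfy $3j\ge2g$.*

*Proof.* The groups $\Gamma_g$ form a braided monoidal groupoid [GKR19]. The assignment $g\mapsto\Lambda^*H_g$ is a strong braided monoidal functor from this groupoid to graded vector spaces. Hence
$$\mathbf R=\bigoplus_gC_*(\Gamma_g;\Lambda^*H_g)$$
is an augmented $E_2$-algebra in chain complexes, with homology ring $R$.

Let $S_g$ be the splitting complex. Its $(k-2)$-simplices are the cosets of $\Gamma_{g_1}\times\dots\times\Gamma_{g_k}$ in $\Gamma_g$, where $g=g_1+\dots+g_k$ and all $g_m>0$. It is $(g-3)$-connected, by [GKR19], Sections 3 and 4. By Shapiro's lemma, the genus $g$ part of the bar construction of $\mathbf R$ is
$$C_*\big(\Gamma_g;\ \tilde C_*(S_g)[2]\otimes\Lambda^*H_g\big).$$
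Its homology therefore lies in levels $j\ge g$.

A second bar construction adds at least $1$ to the level in positive genus. The derived $E_2$-indecomposables are the reduced double bar construction, shifted down by $2$ ([GKR18], Section 13). So their homology lies in levels $j\ge g-1$.

The little discs operad is formal over $\mathbb Q$ [Tam03]. We may thus replace $\mathbf R$ by a differential graded Gerstenhaber algebra, without changing its homology ring or its derived indecomposables. Induction on the genus constructs a minimal free model of this algebra. Its space of generators is the homology of the derived indecomposables, and so lies in levels $j\ge g-1$.

The Gerstenhaber bracket adds genera, and adds $1$ to the sum of the levels. So all iterated brackets of generators also satisfy $j\ge g-1$. As a commutative algebra, a free Gerstenhaber algebra is free on the span of these brackets.

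Now forget the bracket and pass to the minimal commutative model $\mathbf M=\operatorname{Sym}Y$. The space $Y$ is the homology of the complex of commutative indecomposables. It again lies in levels $j\ge g-1$.

This inequality implies $3j\ge2g$, unless $(g,j)$ is $(1,0)$ or $(2,1)$. By minimality, $Y_{1,0}=R_{1,0}$ has basis $x,y$. By (2.1), the differential vanishes on $Y_{2,1}$. Since boundaries are decomposable, $Y_{2,1}$ then injects into $R_{2,1}$, and Lemma 4.1 gives (b). ∎

**4.3. Theorem.** — *We have $H\big(\mathbf M/(x,y)\big)_{g,j}=0$ for $3j<2g-4$.*

*Proof.* Write $\varphi=3j-2g$. Consider a free graded commutative differential algebra $\mathbf S$ with an even generator $a$ of genus $2$ and level $1$. Suppose that $a$ is a cycle whose homology class is nilpotent, and that $H(\mathbf S/a)$ lies in $\varphi\ge m$. We claim that $H(\mathbf S)$ lies in $\varphi\ge m-2$.

Take a nonzero homogeneous class $b\in H(\mathbf S)$. Multiplication by $a$ lowers $\varphi$, so after multiplying by a power of $a$ we may assume that $b\ne0$ and $ab=0$. Consider the exact sequence
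$$0\longrightarrow\mathbf S\xrightarrow{\ a\ }\mathbf S\longrightarrow\mathbf S/a\longrightarrow0.$$
If $b$ has genus $g$ and level $j$, it is the boundary of a nonzero class in $H(\mathbf S/a)_{g+2,j+2}$. Thus $\varphi(b)+2\ge m$, as claimed.

The quotient of $\mathbf M$ by the generators (a) and (b) lies in $\varphi\ge0$. By Proposition 3.4, the generators (b) are nilpotent in the homology of $\mathbf M/(x,y)$ and of each of its quotients. Applying the claim at most twice shows that $H(\mathbf M/(x,y))$ lies in $\varphi\ge-4$. ∎

## 5. Completeness of the motivic relations

We combine the vanishing line with Proposition 3.5, and descend from the stable range one genus at a time.

**5.1. Proposition.** — *Suppose that $3j\le2g-6$. Then:*

(i) *the map $R_{g,j}/xR_{g-1,j}\to\big(R[y^{-1}]/(x)\big)_{g,j}$ is an isomorphism;*

(ii) *the map $x\colon R_{g-1,j-1}\to R_{g,j-1}$ is injective.*

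*Proof.* Put $L=H(\mathbf M/x)$. Since $x$ and $y$ are polynomial generators of $\mathbf M$, there are exact sequences
$$R_{g-1,j}\xrightarrow{x}R_{g,j}\longrightarrow L_{g,j}\longrightarrow R_{g-1,j-1}\xrightarrow{x}R_{g,j-1},\tag{5.1}$$
$$H\big(\mathbf M/(x,y)\big)_{g+1,j+1}\longrightarrow L_{g,j}\xrightarrow{y}L_{g+1,j}.\tag{5.2}$$
The hypothesis gives $3(j+1)<2(g+1)-4$. By Theorem 4.3, the first term of (5.2) vanishes, and it also vanishes for every larger genus. So $L_{g,j}$ injects into $L[y^{-1}]$.

The ring $R[y^{-1}]$ is isomorphic to $K$ via $w$, so $x$ is not a zero divisor in it. Localizing (5.1) therefore gives $L[y^{-1}]=R[y^{-1}]/(x)$. Consider the maps
$$R_{g,j}\longrightarrow L_{g,j}\hookrightarrow\big(R[y^{-1}]/(x)\big)_{g,j}.$$
Their composite is surjective by Proposition 3.5. Hence the second map is bijective and the first is surjective. Both assertions now follow from (5.1). ∎

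**5.2. Corollary.** — *The map $\mathrm{ev}\colon R_{g,j}\to B_{g,j}$ is surjective for $3j\le2g-4$, and injective for $3j\le2g-7$.*

*Proof.* Suppose that $3j\le2g-4$, and let $b\in B_{g,j}$. Some $x^mb$ lies in $\mathrm{ev}(R)$. The inequality persists when $g$ increases, so by induction on $m$ we may assume that $xb=\mathrm{ev}(a)$, with $a\in R_{g+1,j}$.

By Lemma 2.6 (ii), we also have $y^nb=\mathrm{ev}(a')$ for some $n$ and $a'$. Then $y^na-xa'\in N$. By Lemma 2.6 (i), the class $a$ maps to zero in $R[y^{-1}]/(x)$. Proposition 5.1 (i) in genus $g+1$ gives $a\in xR_{g,j}$. Hence $b\in\mathrm{ev}(R)$.

If $3j\le2g-7$, Proposition 5.1 (ii) shows that $x$ is injective on $R_{g',j}$ for every $g'\ge g$. So $N_{g,j}=0$. ∎

**5.3.** *Proof of Theorems 1 and 2.* — Write $V$ for the local system $R^i\pi_*\mathbb Q$. By Lemma 2.6 (iii) and the dual of Corollary 5.2, the map
$$\big(A/(I_g+\psi A)\big)_{(i,j)}\longrightarrow H^j(\Gamma_g;V)\tag{5.3}$$
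is injective for $3j\le2g-4$, and surjective for $3j\le2g-7$. We restore $\psi$ by means of the Gysin sequence
$$H_{(i,j-1)}\longrightarrow H^{j-1}(\Gamma_g;V)\longrightarrow H_{(i,j-2)}\xrightarrow{\ \psi\ }H_{(i,j)}\longrightarrow H^j(\Gamma_g;V).$$

Suppose that $3j\le2g-4$. Then (5.3) is surjective in level $j-1$, so the first arrow is surjective. Therefore
$$\psi\colon H_{(i,j-2)}\longrightarrow H_{(i,j)}\quad\text{is injective.}\tag{5.4}$$
Let $Q\in A_{(i,j)}$ vanish in $H_{(i,j)}$. By the injectivity of (5.3), we have $Q\equiv\psi Q'$ modulo $I_g$, for some $Q'\in A_{(i,j-2)}$. By (5.4), the class of $Q'$ vanishes too. Induction on $j$ gives $Q'\in I_g$, and hence $Q\in I_g$. So the composite (1.3) is injective, which proves Theorem 1.

Suppose now that $3j\le2g-7$. By the surjectivity of (5.3), every class in $H_{(i,j)}$ is tautological modulo $\psi H_{(i,j-2)}$. Induction on $j$ proves Theorem 2. ∎

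**5.4.** *Proof of Theorem 3.* — Let $n_0(i,j)$ count the monomials of bidegree $(i,j)$ divisible by neither $p_{2,0}$ nor $\psi$. Let $r_g(i,j)$ be the dimension of $\mathrm{ev}(R_g(i,j))$, which is the rank of (5.3). For large $g'$ we have
$$r_{g'}(i,j)=\dim\bar A_{(i,j)}=\sum_{m\ge0}n_0(i-2m,j).$$

Suppose that $3j\le2g-4$ and $g'>g$. The ideal $N$ maps to zero in $R[y^{-1}]$, so Proposition 5.1 (i) identifies
$$\mathrm{ev}(R_{g',j})\big/x\,\mathrm{ev}(R_{g'-1,j})\quad\text{with}\quad\big(R[y^{-1}]/(x)\big)_{g',j}.$$
The automorphism $w$ identifies the weight $i$ part of the latter space with the weight $2g'-i$ part of $(K/yK)_{g',j}$. Hence
$$r_{g'}(i,j)-r_{g'-1}(i,j)=n_0(2g'-i,j).$$
Summing over $g'>g$, we obtain
$$r_g(i,j)=\sum_{m\ge0}\big(n_0(i-2m,j)-n_0(2g+2-i+2m,j)\big).$$

By Theorem 1, the injectivity of (5.3), and (5.4), we have
$$\dim\mathscr T_{(i,j)}=\sum_{k\ge0}r_g(i,j-2k).$$
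Since $n(i,j)=\sum_kn_0(i,j-2k)$, this is the first formula of the theorem. The second follows by subtracting $\dim\mathscr T_{(i-2,j)}$. ∎

**5.5. Remarks.** — (i) Take $g=8$, the first genus beyond the verification in [Yin14], and $j=4$. The numbers $n(i,4)$ for $i=6,8,10,12$ are $9,5,2,1$. So the primitive parts of $\mathscr T_{(6,4)}$ and $\mathscr T_{(8,4)}$ have dimensions $8$ and $3$, whereas their stable dimensions are $9$ and $5$.

(ii) The slope in Theorem 4.3 cannot be improved. In weight $0$, the group $H(\mathbf M/(x,y))_{g,j}$ is $H_j(\Gamma_g,\Gamma_{g-1})$, which is nonzero for $(g,j)=(3k,2k)$ [GKR19]. These classes are even, and do not by themselves contradict the conjecture. Indeed, the surjectivity in Corollary 5.2 only needs $y$ to be injective on the even part of $L$. By (5.2), this would follow in higher levels from the vanishing of the odd homology of $\mathbf M/(x,y)$. We have not proved such a vanishing beyond the range of Theorem 4.3.
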